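\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}

\newcommand{\R}{\mathbb R}
\newcommand{\V}{\mathcal V}
\newcommand{\Q}{\mathcal Q}
\newcommand{\dv}{\operatorname{div}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem-a}{Theorem A}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{remark-a}{Remark A}
\newtheorem{remarks}{Remarks}[section]
\numberwithin{equation}{section}

\title[On blow-up for the fractional NLS]{On finite time blow-up for the mass critical fractional Schr\"odinger and half-wave equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the focusing Schr\"odinger equation with dispersion $(-\Delta)^s$, $s\ge 1/2$, and mass critical power nonlinearity. We show that in dimension $d\ge2$ every radial solution with negative energy blows up in finite time. In dimension one the same holds for even solutions with less than twice the mass of the ground state. The half-wave and biharmonic equations are included. The proof uses the Kato smoothing effect generated by an odd weight of fractional order.
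\end{abstract}
\maketitle

\section{Introduction}

The subject of this paper is the initial value problem (IVP) for the focusing fractional nonlinear Schr\"odinger equation
\begin{equation}\label{NLS}
\begin{cases}
i\partial_tu=D^{2s}u-|u|^{2\sigma}u,\qquad x\in\R^d,\\
u(x,0)=u_0(x),
\end{cases}
\end{equation}
where $D=(-\Delta)^{1/2}$, $s\ge1/2$, $\sigma>0$ and $(d-2s)\sigma\le 2s$. The value $s=1/2$ gives the half-wave equation, $s=1$ the classical NLS, and $s=2$ the biharmonic NLS.

As in \cite{BHL}, a \emph{solution} on $[0,T)$ is a function $u\in C([0,T):H^{2s}(\R^d))$ satisfying \eqref{NLS}. By Sobolev embedding $u\in C^1([0,T):L^2)$. It conserves the mass $\|u\|_2^2$ and the energy
\[
E(u)=\frac12\|D^su\|_2^2-\frac1p\|u\|_p^p,\qquad p=2\sigma+2 .
\]
The scaling of the equation preserves the mass when $\sigma=2s/d$, the \emph{mass critical} case.

For $s=1$ and $\sigma\ge 2/d$, Glassey \cite{Gl} proved that solutions with negative energy and finite variance blow up in finite time. Ogawa and Tsutsumi \cite{OT1,OT2} localized his argument and reached radial solutions, and the critical one-dimensional equation, without finite variance. In the critical case these proofs use that the virial $\operatorname{Im}\int\bar u\,x\cdot\nabla u$ is the time derivative of a nonnegative quantity. This structure is lost when $s\neq1$. Blow-up is nevertheless observed numerically, see \cite{FIP,KSM}. The best general results that we know of are the following.

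\begin{theorem-a}[\cite{BHL,BL}]
Let $d\ge2$ and let $u$ be a radial solution of \eqref{NLS} on $[0,T)$ with $E(u_0)<0$.
\begin{enumerate}
\item[\rm(1)] If $1/2<s<1$ and $2s/d<\sigma<2s$, then $T<\infty$.
\item[\rm(2)] If $1/2<s<1$ and $\sigma=2s/d$, then either $T<\infty$, or $\|D^su(t)\|_2\ge c\,t^s$ for all large $t$.
\item[\rm(3)] If $s=2$ and $\sigma=4/d$, then either $T<\infty$, or $\|\Delta u(t)\|_2$ is unbounded on $[0,\infty)$.
\end{enumerate}
\end{theorem-a}

\begin{remark-a}\hskip10pt
\begin{enumerate}
\item[(1)] Parts (2) and (3) leave open whether the singularity forms in finite time. For the half-wave equation, the norm inflation proved in \cite{BGV} leaves the same question open for supercritical powers.
\item[(2)] In dimension one, finite time blow-up has been obtained by perturbation of the ground state. See \cite{KLR} for minimal mass solutions of the half-wave equation, and \cite{La} for $s$ close to $1$ and mass close to that of the ground state.
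\item[(3)] For Hartree nonlinearities a substitute for the variance is available, and radial solutions with negative energy do blow up in finite time \cite{FrL,CHKL}. Those arguments use the convolution structure of the nonlinearity.
\end{enumerate}
\end{remark-a}

\subsection{Main Results}

For $d=1$ let $m_*>0$ be the largest constant such that
\begin{equation}\label{GN}
\frac1{2s+1}\int_\R|f|^{4s+2}dx\le\Big(\frac{\|f\|_2^2}{m_*}\Big)^{2s}\|D^sf\|_2^2,\qquad f\in H^s(\R).
\end{equation}
It is the mass of the ground state $Q$ of $D^{2s}Q+Q=|Q|^{4s}Q$, see \cite{FL} for $s<1$.

\begin{theorem}\label{thm1}
Let $s\ge1/2$ and let $u$ be a solution of the IVP \eqref{NLS} on $[0,T)$ with $E(u_0)<0$ and $\|u_0\|_2^2\le m$. Assume one of the following.
\begin{enumerate}
\item[\rm(i)] $d\ge2$, $\;2s/d\le\sigma<2s$, and $u$ is radial.
\item[\rm(ii)] $d=1$, $\;\sigma=2s$, $\;m<2m_*$, and $u$ is even in $x$.
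\end{enumerate}
Then $T<\infty$. More precisely, with $C=C(d,s,\sigma,m)$,
\begin{equation}\label{life}
T\le C\,\big(1+|E(u_0)|^{-2}\big)\big(1+\|u_0\|_{H^{1/2}}^2\big).
\end{equation}
\end{theorem}

\begin{remarks}\hskip10pt
\begin{enumerate}
\item[(1)] Part (i) contains the mass critical equation for every $d\ge2$ and every $s\ge1/2$. It therefore excludes the infinite time alternative in Theorem A (2) and (3). It also gives finite time blow-up for the radial half-wave equation in the whole range $1/d\le\sigma<1/(d-1)$.

\item[(2)] Part (ii) applies to the cubic half-wave equation on the line. By the local theory in \cite{KLR}, every even $u_0\in H^1(\R)$ with $E(u_0)<0$ and $\|u_0\|_2^2<2\|Q\|_2^2$ generates a solution whose $H^{1/2}$-norm becomes unbounded in finite time. The data $\lambda Q$, $1<\lambda<\sqrt2$, are examples.

\item[(3)] The bound \eqref{life} involves only quantities that are continuous in $H^s$. So it passes to energy class solutions which are limits, on compact time intervals, of solutions as in the theorem.

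\item[(4)] Our use of a weighted smoothing term parallels the work of Linares and Ponce \cite{LP} on the Benjamin--Ono equation. They run an energy estimate with an odd weight of fractional order, such as $x\langle x\rangle^{2\theta}$. The commutator with the nonlocal dispersion is a weighted smoothing term, in the sense of Kato \cite{Ka}, plus a remainder controlled in $L^2$. Hence a weighted quantity at two times controls a weighted derivative in between, and this gain is then used to absorb the other terms.

Here we subtract from the virial multiplier $x$ an odd weight of size $|x|^{1+2s}$ near the origin. The resulting smoothing term $S$ plays the role of $\||x|^sD^su\|_2^2$. It absorbs the nonlinear error and, above all, \emph{it dominates the virial itself}. This replaces the missing variance. The exponent is dictated by scaling: the remainder must be controlled by the mass, and $|x|\,|\xi|$ must be controlled by $1+(|x|\,|\xi|)^{2s}$.

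\item[(5)] At each fixed scale our weight is a localized virial weight of the type used in \cite{OT1,BHL,BL}. Such a weight equals $x$ on a ball, so it gives no smoothing there. We average these weights over all smaller scales, and at the end we let the largest scale shrink to zero. Virial identities at many scales were used earlier, for a different purpose, by Merle and Rapha\"el \cite{MR}.

\item[(6)] We do not treat solutions without symmetry, masses $m\ge 2m_*$ in dimension one, or $s<1/2$.
\end{enumerate}
\end{remarks}

\section{Preliminaries}

We write $(f,h)=\operatorname{Re}\int f\bar h\,dx$, $\;A=D^{2s}$, and $\|f\|_{H^s}=\|(1-\Delta)^{s/2}f\|_2$. For $\lambda>0$ and $j\in\mathbb Z$ set
\[
f^\lambda(x)=\lambda^{d/2}f(\lambda x),\qquad f_j=f^{2^j}.
\]
We fix two smooth radial functions $g,\chi$ with values in $[0,1]$:
\begin{itemize}
\item $g$ is nondecreasing in $|x|$, $g=0$ for $|x|\le1$, and $g=1$ for $|x|\ge2$;
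\item $\chi=1$ for $1/2\le|x|\le4$, and $\chi$ is supported in $\{1/4\le|x|\le8\}$.
\end{itemize}
We put
\[
\theta=1-g^2,\qquad X_0(x)=x\,\theta(x),\qquad Z(x)=x-X_0(x)=x\,g^2(x).
\]
Since $g$ is radial and nondecreasing,
\begin{equation}\label{mono}
\xi\cdot\nabla Z(x)\,\xi\ge g^2(x)|\xi|^2,\qquad x,\xi\in\R^d.
\end{equation}

\subsection{Identities}

For a real vector field $V\in W^{1,\infty}$ define
\[
\Lambda_Vf=V\cdot\nabla f+\tfrac12(\dv V)f,\qquad
\V_V(f)=\operatorname{Im}\int\bar f\,V\cdot\nabla f\,dx=(-i\Lambda_Vf,f).
\]
The operator $\Lambda_V:H^1\to L^2$ is skew-symmetric. Multiplication by $V$ is bounded on $H^{1/2}$, so
\begin{equation}\label{half}
|\V_V(f)|\le C\|V\|_{W^{1,\infty}}\|f\|_{H^{1/2}}^2.
\end{equation}

\begin{lemma}\label{lem-id}
If $u$ is a solution of \eqref{NLS}, then
\begin{equation}\label{Id1}
\frac{d}{dt}\V_V(u)=2(\Lambda_Vu,Au)-\frac{\sigma}{\sigma+1}\int\dv V\,|u|^p\,dx.
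\end{equation}
If $V^{(\lambda)}(x)=\lambda V(x/\lambda)$ and $f\in H^{2s}$, then
\begin{equation}\label{Id2}
\V_{V^{(\lambda)}}(f)=\V_V(f^\lambda),\qquad
(\Lambda_{V^{(\lambda)}}f,Af)=\lambda^{-2s}(\Lambda_Vf^\lambda,Af^\lambda).
\end{equation}
Finally, for $f,h\in C_0^\infty(\R^d)$ and the field $V(x)=x$,
\begin{equation}\label{Id3}
(\Lambda_xf,Ah)+(Af,\Lambda_xh)=2s\,(Af,h).
\end{equation}
\end{lemma}

\begin{proof}
Since $2s\ge1$, we have $u\in C([0,T):H^1)\cap C^1([0,T):L^2)$. Taking difference quotients,
\[
\frac d{dt}\V_V(u)=2(-i\Lambda_Vu,\partial_tu)=2(\Lambda_Vu,Au-|u|^{2\sigma}u).
\]
Integration by parts gives $2(\Lambda_Vu,|u|^{2\sigma}u)=(1-\frac2p)\int\dv V|u|^p$, which proves \eqref{Id1}. The identities \eqref{Id2} are changes of variables. To get \eqref{Id3}, differentiate $(Af^\lambda,h^\lambda)=\lambda^{2s}(Af,h)$ at $\lambda=1$.
\end{proof}

\subsection{Inequalities}

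Remainders will be measured in the norm
\[
\|f\|_W^2=\int W|f|^2dx,\qquad W(x)=\min\{|x|,|x|^{-1}\}^{1/2}.
\]
Since $\sum_jW(2^{-j}x)\le C$, it is summable over scales:
\begin{equation}\label{sumW}
\sum_{j\le0}\|f_j\|_W^2\le C\|f\|_2^2.
\end{equation}
Also $\int(1+|x|)^{-d-2s}W^{-1}dx<\infty$, because $1/2<\min\{d,2s\}$. The Cauchy--Schwarz inequality then gives
\begin{equation}\label{tail1}
\int\frac{|f(x)|}{(1+|x|)^{d+2s}}\,dx\le C\|f\|_W,
\end{equation}
and, applied on $\R^{2d}$,
\begin{equation}\label{tail2}
\iint\frac{|f(x)|\,|f(y)|}{(1+|x|+|y|)^{d+2s}}\,dx\,dy\le C\|f\|_W^2.
\end{equation}

The smoothing term is
\begin{equation}\label{defS}
S(f)=\sum_{j\le0}\|D^s(gf_j)\|_2^2 .
\end{equation}

\begin{lemma}\label{lem-S}
If $f\in H^{2s}(\R^d)$, then $S(f)<\infty$ and
\begin{equation}\label{I1}
\sum_{j\le0}\|\chi f_j\|_{H^s}^2\le C\big(S(f)+\|f\|_2^2\big).
\end{equation}
\end{lemma}

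\begin{proof}
Let $\eta\in C_0^\infty(\R^d)$ and split $h=(1-\theta(D))h+\theta(D)h$. The first part is bounded in $H^s$ by $C\|D^sh\|_2$. The second is a convolution with a Schwartz function. Hence
\begin{equation}\label{loc}
\|\eta h\|_{H^s}\le C_\eta\Big(\|D^sh\|_2+\int\frac{|h(x)|}{(1+|x|)^{d+2s}}\,dx\Big).
\end{equation}
With $\eta=1-g$ and H\"older's inequality this gives
\[
\|D^s(gf_j)\|_2\le C\big(\|D^sf_j\|_2+\|f_j\|_p\big)=C\big(2^{sj}\|D^sf\|_2+2^{jd\sigma/p}\|f\|_p\big),
\]
so $S(f)<\infty$.

Next, $g(8x)=1$ on the support of $\chi$, and $g(8\,\cdot)f_j$ is the dilate of $gf_{j-3}$ with $\lambda=8$. By \eqref{loc} with $\eta=\chi$, $h=g(8\,\cdot)f_j$, and by \eqref{tail1},
\[
\|\chi f_j\|_{H^s}\le C\big(\|D^s(gf_{j-3})\|_2+\|f_j\|_W\big).
\]
Squaring, summing and using \eqref{sumW} we obtain \eqref{I1}.
\end{proof}

The next lemma shows that $S$ controls the virial.

\begin{lemma}\label{lem-V}
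Let $V$ be a Lipschitz field supported in $\{|x|\le2\}$, with $V(0)=0$. Then for $f\in H^{2s}(\R^d)$
\begin{equation}\label{I2}
|\V_V(f)|\le C_V\big(S(f)+\|f\|_2^2\big).
\end{equation}
\end{lemma}

\begin{proof}
Let $\phi(x)=\theta(x/2)-\theta(x)$. Then $\chi=1$ on the support of $\phi$, and $\sum_{j\le0}\phi(2^{-j}x)=1$ for $0<|x|\le2$. By \eqref{Id2},
\[
\V_V(f)=\sum_{j\le0}\V_{V_j}(\chi f_j),\qquad V_j(x)=\phi(x)\,2^{-j}V(2^jx).
\]
Since $V(0)=0$, the fields $V_j$ are uniformly bounded in $W^{1,\infty}$. Now use \eqref{half}, $s\ge1/2$ and \eqref{I1}.
\end{proof}

We also need a form of the radial Sobolev inequality of Strauss \cite{St}, see also \cite{CO}.

\begin{lemma}\label{lem-rad}
Let $d\ge2$, $\sigma<2s$ and $q=2s/(2s-\sigma)$. For radial $f\in H^s(\R^d)$ and $\mu,\delta>0$,
\begin{equation}\label{I3}
\mu\int_{|x|\ge1}|f|^p\,dx\le\delta\|D^sf\|_2^2+C_\delta\,\mu^q\,\|f\|_2^{2+2\sigma q}.
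\end{equation}
\end{lemma}

\begin{proof}
Let $P_N$, $N\in2^{\mathbb Z}$, be radial Littlewood--Paley projections. The Fourier transform of the surface measure of the unit sphere is $O(|x|^{-(d-1)/2})$. Thus for $|x|\ge1$
\[
|P_Nf(x)|\le C\int_0^{2N}|\widehat{P_Nf}(\rho)|\,\rho^{(d-1)/2}d\rho\le CN^{1/2}\|P_Nf\|_2 .
\]
By H\"older's inequality,
\[
\|P_Nf\|_{L^p(|x|\ge1)}\le CN^{\sigma/p}\min\{\|f\|_2,\,N^{-s}\|D^sf\|_2\}.
\]
Since $0<\sigma/p<s$, summation in $N$ gives
\[
\int_{|x|\ge1}|f|^p\,dx\le C\|f\|_2^{p-\sigma/s}\|D^sf\|_2^{\sigma/s}.
\]
As $\sigma/s<2$, Young's inequality yields \eqref{I3}.
\end{proof}

\subsection{A General Estimate}

The loss of kinetic energy caused by truncating the multiplier $x$ at scale one is
\begin{equation}\label{defQ}
\Q(f)=2s\|D^sf\|_2^2-2(\Lambda_{X_0}f,Af).
\end{equation}
The following lower bound is our counterpart of the ``General Argument'' in \cite{LP}. It is essential that the remainder is $\|f\|_W^2$ and not $\|f\|_2^2$.

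\begin{proposition}\label{GEN}
Let $\delta>0$. Let $G_1,\dots,G_n$ be smooth real functions which vanish for $|x|\le1$ and are constant for $|x|\ge2$, with $\sum_kG_k^2=1$ there. Suppose that
\begin{equation}\label{hyp}
\xi\cdot\nabla Z(x)\,\xi\ge\Big(\sum_kG_k^2(x)-\delta\Big)|\xi|^2,\qquad x,\xi\in\R^d .
\end{equation}
Then for all $f\in H^{2s}(\R^d)$
\begin{equation}\label{A1}
\Q(f)\ge2s\sum_k\|D^s(G_kf)\|_2^2-3s\delta\|\chi f\|_{H^s}^2-C\|f\|_W^2,
\end{equation}
where $C$ depends on $d$, $s$, $\delta$ and the $G_k$.
\end{proposition}

\begin{proof}
All terms are continuous on $H^{2s}$, so we may take $f$ in the Schwartz class. Then
\[
\Q(f)-2s\sum_k\|D^s(G_kf)\|_2^2=(Bf,f),\qquad B=2sA-[A;\Lambda_{X_0}]-2s\sum_kG_kAG_k .
\]
We write $B=(B-\chi B\chi)+\chi B\chi$.

On one hand, the Schwartz kernel $B(x,y)$ vanishes on $\{|x|<1,\ |y|<1\}$. Indeed, $X_0=x$ and $G_k=0$ on the unit ball, so this follows from \eqref{Id3}. It also vanishes on $\{|x|>2,\ |y|>2\}$, where $X_0=0$ and $\sum_kG_k(x)G_k(y)=1$. Therefore the kernel $(1-\chi(x)\chi(y))B(x,y)$ of $B-\chi B\chi$ is supported where
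\[
|x|\le\tfrac12,\ |y|\ge1,\qquad\text{or}\qquad|x|\ge4,\ |y|\le2,
\]
or where the same holds with $x$ and $y$ exchanged. On this set $|x-y|\ge c(1+|x|+|y|)$.

Off the diagonal, $A$ has the kernel $K(x-y)=c_{d,s}|x-y|^{-d-2s}$, with $c_{d,s}=0$ if $s$ is an integer. There $[A;\Lambda_{X_0}]$ has the kernel
\[
-(X_0(x)-X_0(y))\cdot\nabla K(x-y)-\tfrac12\big(\dv X_0(x)+\dv X_0(y)\big)K(x-y).
\]
Hence $|B(x,y)|\le C|x-y|^{-d-2s}$ for $x\ne y$, and \eqref{tail2} gives
\begin{equation}\label{A2}
|((B-\chi B\chi)f,f)|\le C\|f\|_W^2 .
\end{equation}

On the other hand, take $\chi_1\in C_0^\infty$ with $0\le\chi_1\le1$ and $\chi_1=1$ on the support of $\chi$. The operator $\theta(D)A$ has a smooth kernel, and $(1-\theta(D))A$ has symbol in $S^{2s}_{1,0}$. Thus $P=\chi_1B\chi_1$ is a pseudo-differential operator of order $2s$. Modulo $S^{2s-1}_{1,0}$, its symbol for $|\xi|\ge2$ is
\[
2s\,\chi_1^2(x)\,|\xi|^{2s-2}\Big(\xi\cdot\nabla Z(x)\,\xi-\sum_kG_k^2(x)|\xi|^2\Big)\ge-2s\delta|\xi|^{2s}.
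\]
We recall G\aa rding's inequality \cite[Ch.~7, \S6]{Ta}. If an operator has symbol in $S^{2s}_{1,0}$ whose real part is at least $c|\xi|^{2s}$ for large $|\xi|$, with $c>0$, then the real part of its quadratic form is bounded below by $-C\|\cdot\|_2^2$. Applying this to $P+3s\delta(1-\Delta)^s$ and to the function $\chi f$, we get
\begin{equation}\label{A3}
(\chi B\chi f,f)=(P\chi f,\chi f)\ge-3s\delta\|\chi f\|_{H^s}^2-C\|\chi f\|_2^2 .
\end{equation}
Since $\|\chi f\|_2\le C\|f\|_W$, \eqref{A2} and \eqref{A3} give \eqref{A1}.
\end{proof}

\section{Proof of Theorem \ref{thm1}}

Write $E=E(u_0)<0$. From now on constants may depend on $d,s,\sigma,m$. The proof has four steps. Parts (i) and (ii) differ only in Step 2.

\medskip
\noindent\underline{\bf Step 1}. \emph{The weight.} Let $c_s=1-4^{-s}$, so that $c_s\sum_{j\le0}4^{sj}=1$. Define
\begin{equation}\label{defX}
X(x)=c_s\sum_{j\le0}4^{sj}\,x\,\theta(2^{-j}x)=c_s\sum_{j\le0}4^{sj}X_0^{(2^j)}(x).
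\end{equation}
The series converges in $C^1$, and $X$ is supported in $\{|x|\le2\}$. The same is true of
\[
\widetilde X=X-(x\cdot\nabla)X=c_s\sum_{j\le0}4^{sj}\widetilde X_0^{(2^j)},\qquad \widetilde X_0=-x\,(x\cdot\nabla\theta).
\]
Both fields vanish at the origin. By Lemma \ref{lem-V}, if $v\in H^{2s}$ and $\|v\|_2^2\le m$, then
\begin{equation}\label{e1}
|\V_X(v)|+|\V_{\widetilde X}(v)|\le C_1\,(S(v)+m).
\end{equation}
Since $\dv Z$ is bounded, nonnegative, and zero for $|x|\le1$, the function
\[
\Psi(x)=d-\dv X(x)=c_s\sum_{j\le0}4^{sj}(\dv Z)(2^{-j}x)
\]
satisfies
\begin{equation}\label{e2}
0\le\Psi(x)\le C\min\{|x|,1\}^{2s}.
\end{equation}

By \eqref{Id2} and \eqref{defQ}, the factor $4^{sj}$ in \eqref{defX} exactly compensates the scaling of $A$:
\[
2(\Lambda_Xv,Av)=2s\|D^sv\|_2^2-c_s\sum_{j\le0}\Q(v_j).
\]
The series converges because $\Lambda_V:H^1\to L^2$ depends continuously on $V\in W^{1,\infty}$.

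Fix $R>0$ and put $v=u(t)^R$ and $\mu=R^{2s-d\sigma}$. We apply \eqref{Id1} with $V=X^{(R)}$. Using \eqref{Id2} and $2s\|D^su\|_2^2=4sE+\frac{2s}{\sigma+1}\|u\|_p^p$, we find
\begin{equation}\label{e3}
\frac d{dt}\V_{X^{(R)}}(u)=4sE-R^{-2s}\,\mathcal D(v),
\end{equation}
where
\begin{equation}\label{e4}
\mathcal D(v)=c_s\sum_{j\le0}\Q(v_j)-\frac{\mu}{\sigma+1}\int\big(\sigma\Psi-(d\sigma-2s)\big)|v|^p\,dx .
\end{equation}

\medskip
\noindent\underline{\bf Step 2}. \emph{The smoothing estimate.} We claim that there are $\kappa,C_2>0$ and $\beta\ge0$, independent of $R$ and $t$, such that
\begin{equation}\label{e5}
\mathcal D(v)\ge\kappa\,S(v)-C_2(1+R^{-\beta}).
\end{equation}
Note that $\|v_j\|_2^2\le m$, that each $v_j$ has the symmetry of $u$, and that $S(v)<\infty$.

\smallskip
\noindent{\bf Case 1}: hypothesis (i). By \eqref{mono}, Proposition \ref{GEN} applies with $n=1$, $G_1=g$ and any $\delta>0$. We apply it to each $v_j$ and sum. From \eqref{I1} and \eqref{sumW},
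\begin{equation}\label{e6}
\sum_{j\le0}\Q(v_j)\ge2s\,S(v)-C\delta\,(S(v)+m)-C_\delta ,
\end{equation}
with $C$ independent of $\delta$.

For the nonlinear term we use that
\[
\sigma\Psi-(d\sigma-2s)\le C\min\{|x|,1\}^{d\sigma}.
\]
If $d\sigma=2s$ this is \eqref{e2}. If $d\sigma>2s$, then by \eqref{e2} the left side is bounded, and it is negative near the origin. Since
\[
2^{jd\sigma}\int_{2^j\le|x|\le2^{j+1}}|v|^p\,dx=\int_{1\le|x|\le2}|v_j|^p\,dx,
\]
the integral in \eqref{e4} is at most
\[
C\sum_{j\le0}\int_{|x|\ge1}|\chi v_j|^p\,dx+C\int_{|x|\ge1}|gv|^p\,dx .
\]
We apply Lemma \ref{lem-rad} to each term. Observe that
\[
\sum_{j\le0}\|\chi v_j\|_2^{2+2\sigma q}\le m^{\sigma q}\sum_{j\le0}\|\chi v_j\|_2^2\le C.
\]
Together with \eqref{I1} this gives
\begin{equation}\label{e7}
\frac{\mu}{\sigma+1}\int\big(\sigma\Psi-(d\sigma-2s)\big)|v|^p\,dx\le C\delta\,(S(v)+m)+C_\delta\,\mu^q .
\end{equation}
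Fixing $\delta$ small in \eqref{e6} and \eqref{e7}, we obtain \eqref{e5} with $\beta=(d\sigma-2s)q$.

\smallskip
\noindent{\bf Case 2}: hypothesis (ii). Now $\mu=1$ and $p=4s+2$. Put $\psi=Z'$. This function is even and nonnegative, and it equals $0$ for $|x|\le1$ and $1$ for $|x|\ge2$. After rescaling each term of $\Psi$, \eqref{e4} becomes
\begin{equation}\label{e8}
\mathcal D(v)=c_s\sum_{j\le0}\Big(\Q(v_j)-\frac{2s}{2s+1}\int\psi\,|v_j|^p\,dx\Big).
\end{equation}
Let $f$ be one of the $v_j$, and set $\gamma=(m/2m_*)^{2s}<1$.

In order to keep the sharp constant in \eqref{GN}, we cut $\psi$ into thin layers. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. For an integer $N\ge1$ put
\[
h_k=\vartheta(N\psi-k),\qquad k=0,1,2,\dots
\]
Only finitely many $h_k$ are nonzero. They are even, vanish for $|x|\le1$, and are constant for $|x|\ge2$. For $\tau\ge0$ and $\ell>0$, the sum $\sum_k\vartheta(\tau-k)^\ell$ lies between $\lfloor\tau\rfloor$ and $\lceil\tau\rceil$. Hence
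\begin{equation}\label{e9}
\Big|\psi-\frac1N\sum_kh_k^\ell\Big|\le\frac1N\,\mathbf 1_{\{1\le|x|\le2\}},\qquad\ell=2,\ p .
\end{equation}

Let $h_k^\pm=\mathbf 1_{\{\pm x>0\}}h_k$, which are smooth functions. Since $f$ is even, $\|h_k^\pm f\|_2^2\le m/2$. So \eqref{GN} gives
\[
\frac1{2s+1}\int|h_kf|^p\,dx\le\gamma\big(\|D^s(h_k^+f)\|_2^2+\|D^s(h_k^-f)\|_2^2\big).
\]
The last parenthesis equals $\|D^s(h_kf)\|_2^2-2(A(h_k^+f),h_k^-f)$. The cross term involves only the kernel $K(x-y)$ with $x\le-1$ and $y\ge1$, so by \eqref{tail2} it is $O(\|f\|_W^2)$. We now use \eqref{e9} with $\ell=p$, and \eqref{GN} for $\chi f$, to obtain
\begin{equation}\label{e10}
\frac{2s}{2s+1}\int\psi|f|^p\,dx\le\frac{2s\gamma}{N}\sum_k\|D^s(h_kf)\|_2^2+\frac CN\|\chi f\|_{H^s}^2+C_N\|f\|_W^2,
\end{equation}
with $C$ independent of $N$.

Next write $\Q=(1-\gamma)\Q+\gamma\Q$ and apply Proposition \ref{GEN} twice, with $\delta=1/N$. For the first term take $G_1=g$. For the second take $G_k=N^{-1/2}h_k$, which is allowed by \eqref{e9} with $\ell=2$. Subtracting \eqref{e10}, the sums over $k$ cancel, and
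\[
\Q(f)-\frac{2s}{2s+1}\int\psi|f|^p\,dx\ge2s(1-\gamma)\|D^s(gf)\|_2^2-\frac CN\|\chi f\|_{H^s}^2-C_N\|f\|_W^2 .
\]
We insert this in \eqref{e8}, use \eqref{I1} and \eqref{sumW}, and fix $N$ large. This proves \eqref{e5} with $\beta=0$.

\medskip
\noindent\underline{\bf Step 3}. \emph{The virial at a fixed scale.} Define $R_0\ge1$ by
\[
R_0^{2s}=1+\frac{C_2}{s|E|},
\]
and let $y(t)=-\V_{X^{(R_0)}}(u(t))$. By \eqref{e3} and \eqref{e5},
\[
y'(t)\ge4s|E|-2C_2R_0^{-2s}\ge2s|E| .
\]
For $0<R\le R_0$ we have $\|X^{(R)}\|_{W^{1,\infty}}\le CR_0$. So \eqref{half} gives
\begin{equation}\label{e11}
|\V_{X^{(R)}}(f)|\le C_3R_0\|f\|_{H^{1/2}}^2,\qquad0<R\le R_0 .
\end{equation}
We introduce the constants
\[
\nu=1+\beta,\qquad\epsilon=\frac{\kappa}{2\nu C_1},\qquad C_4=C_2+\kappa m,\qquad L=1+\frac{2C_4}{\epsilon},
\]
and the times
\[
t_1=\frac{L+C_3R_0\|u_0\|_{H^{1/2}}^2}{2s|E|},\qquad t_2=t_1+\frac{R_0^{2s}}{2s\epsilon}.
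\]
Since $R_0\le R_0^{2s}$, the time $t_2$ is bounded by the right side of \eqref{life}. It therefore suffices to show that $T\le t_2$.

Suppose that $T>t_2$. The lower bound on $y'$ and \eqref{e11} give
\begin{equation}\label{e12}
y(t_1)\ge L .
\end{equation}

\medskip
\noindent\underline{\bf Step 4}. \emph{The virial at a shrinking scale.} For $t\in[t_1,t_2)$ let
\[
R(t)=\big(2s\epsilon\,(t_2-t)\big)^{1/(2s)}.
\]
Then $R(t_1)=R_0$, $\;R'=-\epsilon R^{1-2s}$, and $R(t)\to0$ as $t\to t_2$. On this interval we set
\[
v=u(t)^{R(t)},\qquad y(t)=-\V_{X^{(R(t))}}(u(t))=-\V_X(v),
\]
which agrees with the previous definition at $t=t_1$.

The map $R\mapsto X^{(R)}$ is $C^1$ with values in $L^\infty$, and $R\,\partial_RX^{(R)}=\widetilde X^{(R)}$. So \eqref{e3} and \eqref{Id2} give
\[
R^{2s}y'=4s|E|R^{2s}+\mathcal D(v)+\epsilon\,\V_{\widetilde X}(v).
\]
We use \eqref{e5}, \eqref{e1} and $\epsilon C_1\le\kappa/2$ to get
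\[
R^{2s}y'\ge\frac\kappa2\,(S(v)+m)-C_4(1+R^{-\beta}).
\]
By \eqref{e1} again, $\frac\kappa2(S(v)+m)\ge\frac{\kappa}{2C_1}\,y=\epsilon\nu y$. Consequently
\[
\frac d{dt}\big(R^\nu y\big)=R^{\nu-2s}\big(R^{2s}y'-\epsilon\nu y\big)\ge-C_4R^{\nu-2s}(1+R^{-\beta})=\frac{C_4}{\epsilon}\,(R^\beta+1)\,R' .
\]
Integrating from $t_1$ and using \eqref{e12} and $R_0\ge1$,
\[
R(t)^\nu y(t)\ge R_0^\nu L-\frac{C_4}{\epsilon}\int_0^{R_0}(\rho^\beta+1)\,d\rho\ge R_0^\nu\Big(L-\frac{2C_4}\epsilon\Big)=R_0^\nu .
\]
Together with \eqref{e11} this yields
\[
C_3R_0\|u(t)\|_{H^{1/2}}^2\ge y(t)\ge\Big(\frac{R_0}{R(t)}\Big)^{\nu}\longrightarrow\infty\qquad\text{as }t\to t_2 .
\]
This is impossible, since $u\in C([0,t_2]:H^{2s})$. Hence $T\le t_2$, and Theorem \ref{thm1} is proved. \qed

\end{document}
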